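\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist{topsep=.4em,itemsep=.1em,parsep=0pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\cH}{\mathcal H}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\pHom}{p\text{-}\mathsf{Hom}}
\newcommand{\cHom}{\mathsf{\#Hom}}
\newcommand{\pcHom}{p\text{-}\mathsf{\#Hom}}
\newcommand{\ghw}{\mathsf{ghw}}
\newcommand{\fhw}{\mathsf{fhw}}
\newcommand{\adw}{\mathsf{adw}}
\newcommand{\subw}{\mathsf{subw}}
\newcommand{\FPT}{\mathsf{FPT}}
\newcommand{\PTIME}{\mathsf{PTIME}}
\newcommand{\wone}{\mathsf{W}[1]}
\newcommand{\one}{\mathbf 1}
\newcommand{\nm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\supp}{supp}
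\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\act}{act}

\title{$\FPT$ iff $\PTIME$ for Homomorphism Problems\\ on Arbitrary Classes of Pattern Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that counts the homomorphisms between two relational structures of total size $N$ in time $N^{O(a\sqrt{\log 2a})}$, where $a$ is the adaptive width of the pattern hypergraph. Assuming $\FPT\ne\wone$, it follows that fixed-parameter tractability is equivalent to polynomial time on every recursively enumerable hypergraph class, for decision and for exact counting. This settles the polynomial-time classification left open by Marx [JACM 2013]. Lanzinger [2026] proved the equivalence for classes of bounded incidence degeneracy or bounded primal independence, and gave a quasipolynomial decision algorithm for the remaining fixed-parameter tractable classes.

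We also sharpen Lanzinger's width bounds to
\[
 \ghw(H)=O\bigl(\mu(H)\,a\sqrt{\log 2a}\bigr),\qquad
 \fhw(H)=O\bigl(\log(2\alpha(H))\,a\sqrt{\log 2a}\bigr),
\]
where $\mu$ is incidence degeneracy and $\alpha$ is primal independence. In the first bound the dependence on $a$ is optimal, already for hypergraphs of degree two.
\end{abstract}

\tableofcontents

\section{Introduction}

A homomorphism from a relational structure $A$, the \emph{pattern}, to a structure $B$ is a map between their domains that sends the tuples of each relation of $A$ into the corresponding relation of $B$. Deciding whether one exists is the common form of constraint satisfaction and Boolean conjunctive query evaluation. We ask which restrictions on the hypergraph $H_A$ of the pattern make this problem tractable. For a hypergraph class $\cH$, the problem is as follows.
\begin{center}
\begin{tabular}{ll}
\multicolumn{2}{l}{$\Hom(\cH)$}\\[2pt]
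\emph{Input} & Structures $A,B$, given by explicit lists of tuples, such that $H_A\in\cH$.\\
\emph{Question} & Is there a homomorphism from $A$ to $B$?
\end{tabular}
\end{center}
The problem $\cHom(\cH)$ asks for the number of homomorphisms. Taking the size of $H_A$ as the parameter gives $\pHom(\cH)$ and $\pcHom(\cH)$.

For bounded rank, Grohe~\cite{Grohe} showed that bounded treewidth characterises both polynomial time and fixed-parameter tractability. For unbounded rank, the two questions have been approached with different members of the hierarchy
\[
 \adw(H)\le\subw(H)\le\fhw(H)\le\ghw(H)
\]
of adaptive, submodular, fractional hypertree and generalised hypertree width. Bounded $\fhw$ gives polynomial time~\cite{GM}. Bounded $\subw$, which is equivalent to bounded $\adw$, characterises fixed-parameter tractability~\cite{Marx13}. Some classes have bounded $\adw$ and unbounded $\fhw$~\cite{Marx11}, and Marx~\cite{Marx13} asked for the polynomial-time classification of this ``gray zone''. For counting, even the parameterised complexity of these classes is listed as open in~\cite{KR,Lan}.

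Lanzinger~\cite{Lan} recently showed that the gray zone contains no class of bounded incidence degeneracy $\mu$ or bounded primal independence $\alpha$. He also showed that decision throughout the gray zone takes time $N^{(\log N)^{1+o(1)}}$, where $N=\nm A+\nm B$. Our main theorem puts the whole gray zone in polynomial time, including its counting problems.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that counts the homomorphisms from $A$ to $B$ in time $N^{O(a\sqrt{\log 2a})}$, where $N=\nm A+\nm B$ and $a=\adw(H_A)$.
\end{theorem}

The implied constant is absolute, and the algorithm is given neither $a$ nor a decomposition. The theorem and its proof have three consequences.

\paragraph{1) $\FPT$ iff $\PTIME$ without a structural hypothesis}
The assumption of bounded $\mu$ or $\alpha$ can be removed from the equivalences between complexity statements in~\cite[Theorem~1.2 and Corollary~5.2]{Lan}.

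\begin{theorem}\label{thm:collapse}
Assume $\FPT\ne\wone$. For every recursively enumerable hypergraph class $\cH$, the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $\cH$ has bounded submodular width.
\item $\cHom(\cH)\in\PTIME$.
\item $\Hom(\cH)\in\PTIME$.
\item $\pcHom(\cH)\in\FPT$.
\item $\pHom(\cH)\in\FPT$.
\end{enumerate}
\end{theorem}

\paragraph{2) Polynomial time beyond fractional hypertree width}
Grohe and Marx~\cite{GM} asked whether $\Hom(\cH)\in\PTIME$ for some class of unbounded $\fhw$. By Theorem~\ref{thm:main}, the class constructed in~\cite{Marx11} is an example. The theorem also answers the first open problem of~\cite{Lan} negatively: no class of bounded submodular width yields an NP-intermediate problem.

\paragraph{3) A sharp comparison of widths}
For $a=\adw(H)\ge2$, \cite[Theorem~1.1]{Lan} bounds $\fhw(H)$ by $O(\mu(H)\,a\log a)$ and by $O(\log(2\alpha(H))\,a\log a)$. The separators used in our algorithm improve both bounds.

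\begin{theorem}\label{thm:width}
Every hypergraph $H$ with $a=\adw(H)$ satisfies
\[
 \ghw(H)=O\bigl(\mu(H)\,a\sqrt{\log 2a}\bigr),\qquad
 \fhw(H)=O\bigl(\log(2\alpha(H))\,a\sqrt{\log 2a}\bigr).
\]
There are hypergraphs of degree two, and hence with $\mu\le2$, for which $a$ is arbitrarily large and $\fhw=\Omega(a\sqrt{\log 2a})$.
\end{theorem}

In particular, the bound $\fhw=O(\mu\cdot\adw)$, left as a possibility in~\cite{Lan}, is false.

\paragraph{Organisation of the paper.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:soft} obtains soft separators from adaptive width and proves Theorem~\ref{thm:width}. Section~\ref{sec:cuts} rounds a soft separator in a way that depends on the values assigned to its vertices. Section~\ref{sec:algo} assembles these roundings into the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:consequences} deduces Theorem~\ref{thm:collapse}. Related work and open problems follow in Sections~\ref{sec:related} and~\ref{sec:conclusion}.

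\section{Preliminaries}\label{sec:prelim}

Logarithms are binary. Implied constants are absolute unless a subscript indicates otherwise.

\subsection{Hypergraphs and Width Functions}

Throughout, $H=(V,E)$ is a finite hypergraph without empty edges or isolated vertices. We put $m=|E|$ and assume $m\ge2$, the other cases being trivial. For $P\subseteq E$, let $V(P)$ be the union of the edges in $P$. A vertex \emph{crosses} $P$ if it lies in $V(P)\cap V(E\setminus P)$. The parameter $\mu(H)$ is the degeneracy of the vertex--edge incidence graph, and $\alpha(H)$ is the largest size of a vertex set meeting each edge at most once.

A \emph{weighting} is a function $y:E\to\mathbb R_{\ge0}$. We write
\[
 y(P)=\sum_{e\in P}y(e),\qquad \nm y=y(E),\qquad y[v]=\sum_{e\ni v}y(e),\qquad \overline y=y/\nm y,
\]
with $\overline 0=0$. The weighting $y|_P$ equals $y$ on $P$ and is zero elsewhere. For $X\subseteq V$, let $\rho^*(X)$ be the least $\nm y$ such that $y[v]\ge1$ on $X$, and let $\rho(X)$ be the same minimum over integral $y$.

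A tree decomposition assigns bags $B_t\subseteq V$ to the nodes of a tree, so that each edge lies in a bag and the bags containing any given vertex form a subtree. For a function $b$ on vertex sets, the $b$-width of $H$ is the minimum of $\max_t b(B_t)$ over tree decompositions. The $\rho^*$-width is $\fhw(H)$ and the $\rho$-width is $\ghw(H)$. The supremum of the $b$-width over monotone submodular $b$ with $b(\emptyset)=0$ and $b(e)\le1$ for all $e\in E$ is $\subw(H)$. Restricting to the set $\mathcal M_H$ of modular such functions gives $\adw(H)$. We abbreviate
\[
 a=\adw(H)\ge1,\qquad \kappa=a\sqrt{\log 2a}.
\]

\subsection{Functions on Edges}

Let $f:E\to[0,1]$. For a vertex $v$, let $I_f(v)$ be the smallest interval containing $f(e)$ for all $e\ni v$, and let $\osc_f(v)$ be its length. A weighting $y$ \emph{covers $f$ at $v$} if $y[v]\ge\osc_f(v)$. It \emph{covers $f$} if it does so at every vertex. We regard $f$ as a soft separator of cost $\nm y$, since each threshold $t$ turns it into an ordinary separator, namely the set of vertices crossing $\{f>t\}$. Put $\clip(x)=\min\{1,\max\{0,x\}\}$.

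Composition with an $L$-Lipschitz function multiplies oscillations by at most $L$. The oscillation of a minimum is at most the sum of the oscillations, and the next lemma refines this.

\begin{lemma}\label{lem:min}
Suppose that $y$ covers $f$ at $v$, that $\zeta$ covers $\psi$ at $v$, and that $\supp\psi\subseteq P$. Then $y|_P+\zeta$ covers $\min\{f,\psi\}$ at $v$.
\end{lemma}
\begin{proof}
If all edges at $v$ lie in $P$, add the two oscillations. Otherwise $\psi$ vanishes on an edge at $v$, so $\min\{f,\psi\}$ takes values in $[0,\osc_\psi(v)]$ on the edges at $v$.
\end{proof}

A \emph{path} is a sequence $e_0,v_1,e_1,\dots,v_n,e_n$ with $v_i\in e_{i-1}\cap e_i$. Given $x:V\to[0,\infty]$, its length is $\sum_i x(v_i)$, and $D_x$ denotes the resulting distance on $E$. A \emph{geodesic} is a shortest path that, subject to this, has the fewest vertices. By shortcutting, its vertices are distinct and only consecutive ones can share an edge. A function that is $L$-Lipschitz for $D_x$ has oscillation at most $Lx(v)$ at $v$.

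\subsection{Assignments and Charges}

The edges of $H=H_A$ are the sets of entries of the tuples of $A$. Nullary relations can be checked directly, and elements in no tuple each multiply the count by $|V(B)|$, so we ignore both. An \emph{assignment} is a map from a subset of $V$ to the domain $V(B)$ of $B$. Let $R_e$ be the set of assignments with domain $e$ that preserve all tuples of $A$ whose set of entries is $e$. Then $|R_e|\le N$, and we may assume $R_e\ne\emptyset$.

Write $R_e[\sigma]$ for the members of $R_e$ agreeing with $\sigma$ on $e\cap\dom\sigma$. We call $\sigma$ \emph{consistent} if every $R_e[\sigma]$ is nonempty. The homomorphisms are the consistent assignments with domain $V$. For consistent $\sigma$, put $\lambda_e(\sigma)=\lceil\log|R_e[\sigma]|\rceil$. Let $\Lambda=1+\lceil\log N\rceil$.

A \emph{layer} is a triple $(X^-,X^+,w)$, where $X^-\subseteq X^+\subseteq V$ and the weighting $w$ satisfies $w[v]\ge1$ on $X^+\setminus X^-$. Its \emph{charge} under a consistent $\sigma$ defined on $X^+$ is the weighting
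\[
 e\mapsto w(e)\bigl(1+\lambda_e(\sigma|_{X^-})-\lambda_e(\sigma|_{X^+})\bigr).
\]
The charge lies between $0$ and $\Lambda w$. It measures the information in the new values and attributes that information to individual edges.

We use the generalised H\"older inequality~\cite{Finner,Friedgut}. Suppose $w[v]\ge1$ on $Y\subseteq V$, and let each $p_e$ be a nonnegative function of total at most $1$ on the assignments with domain $e\cap Y$. Then, with $0^0=1$,
\begin{equation}\label{eq:holder}
 \sum_{\sigma:Y\to V(B)}\ \prod_{e\in E}p_e(\sigma|_{e\cap Y})^{w(e)}\le1.
\end{equation}

\begin{lemma}\label{lem:kraft}
Let $\tau$ be consistent, and let $(X_s^-,X_s^+,w_s)$, $1\le s\le n$, be layers with $X_s^-\subseteq\dom\tau\cup\bigcup_{s'<s}X_{s'}^+$. Put $X=\dom\tau\cup\bigcup_sX_s^+$. Let $P\subseteq E$, and suppose that every vertex of $X$ crossing $P$ lies in $\dom\tau$. For a consistent extension $\sigma$ of $\tau$ to $X$, let $c^\sigma$ be the sum of the charges of the layers. Then $c^\sigma(P)$ depends only on $\sigma|_{V(P)}$, and
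\[
 \sum 2^{-c^\sigma(P)}\le1,
\]
where the sum has one term for each distinct restriction $\sigma|_{V(P)}$.
\end{lemma}
\begin{proof}
Let $Y_s$ consist of the vertices of $X_s^+\cap V(P)$ that lie neither in $\dom\tau$ nor in an earlier $X_{s'}^+$. The charge $c_s(P)$ of layer $s$ depends only on $\tau$ and the values on $Y_1,\dots,Y_s$. Fix the values on $Y_1,\dots,Y_{s-1}$. For $e\in P$, consider
\[
 p_e=\bigl|R_e[\sigma|_{X_s^+}]\bigr|\big/\bigl|R_e[\sigma|_{X_s^-}]\bigr|
\]
as a function of the values on $e\cap Y_s$. The denominator counts a fixed set and the numerators count disjoint subsets of it, so $p_e$ has total at most $1$. Moreover, $2^{-c_s(P)}\le\prod_{e\in P}p_e^{w_s(e)}$. No vertex of $Y_s$ crosses $P$, so \eqref{eq:holder} applies to $w_s|_P$. Hence the sum of $2^{-c_s(P)}$ over the values on $Y_s$ is at most $1$. Apply this for $s=n,\dots,1$.
\end{proof}

In particular, given a layer $(X^-,X^+,w)$, a consistent assignment to $X^-$ has at most $2^{\Lambda\nm w}$ consistent extensions to any set between $X^-$ and $X^+$. As in~\cite{GM}, its consistent extensions to $X^+$ can therefore be listed, one vertex at a time, in time $N^{O(1+\nm w)}$.

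\section{Soft Separators and Adaptive Width}\label{sec:soft}

\subsection{Balanced Soft Separators}

We apply the minimax argument of~\cite{Lan} to a semidefinite relaxation, which can then be rounded by the theorem of Arora, Rao and Vazirani.

\begin{proposition}[{\cite[Theorem~1]{ARV}}]\label{prop:arv}
There is a constant $c>0$ with the following property. Let $\mathbf v_1,\dots,\mathbf v_n$ be unit vectors such that $d(i,j)=1-\langle\mathbf v_i,\mathbf v_j\rangle$ satisfies the triangle inequality and has average at least $1/4$. Then there are two sets of at least $cn$ indices each, at $d$-distance at least $c/\sqrt{\log n}$.
\end{proposition}

\begin{lemma}\label{lem:soft}
There is a constant $\delta>0$ with the following property. Given a rational probability distribution $\pi$ on $E$, one can compute $g:E\to[0,1]$ and a cover $y$ of $g$ with $\nm y=O(\kappa)$ such that each of the two \emph{sides} $\{g>0\}$ and $\{g<1\}$ has at most one edge or has $\pi$-weight at most $1-\delta$. All values of $g$ and $y$ are multiples of $2^{-\lceil\log m\rceil}$. The algorithm is deterministic and takes time $2^{O(\kappa)}$ times a polynomial.
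\end{lemma}
\begin{proof}
To meet the condition on the values, round $g$ down and $y$ up at the end, and add a further $2^{-\lceil\log m\rceil}$ to each $y(e)$. This enlarges neither side and increases $\nm y$ by at most $2$. If some edge $e$ has $\pi(e)\ge1/4$, take $g=y=\one_{\{e\}}$. Assume from now on that there is no such edge.

\smallskip\emph{The relaxation.}
Let $\mathcal D$ be the set of functions $d(e,e')=1-\langle\mathbf v_e,\mathbf v_{e'}\rangle$, with unit vectors $\mathbf v_e$, that satisfy $d\le1$, the triangle inequality, and
\begin{equation}\label{eq:spread}
 \sum_{e'\in E}\pi(e')\,d(e,e')\ge1/2\qquad\text{for all }e\in E.
\end{equation}
This set is compact and convex, and $x_d(v)=\max_{e,e'\ni v}d(e,e')$ is convex in $d$.

Fix $b\in\mathcal M_H$ and a tree decomposition whose bags have $b$-value at most $a$. By the centroid argument~\cite[proof of Lemma~3.4]{Lan}, some bag $S$ is \emph{balanced}: the edges meeting any one component of $H-S$ have $\pi$-weight at most $1/2$. Group the edges according to the component they meet, giving each edge contained in $S$ a group of its own. Assigning orthonormal vectors to the groups gives $d\in\mathcal D$ with $x_d\le\one_S$. By the minimax theorem~\cite{Sion},
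\[
 \min_{d\in\mathcal D}\max_{b\in\mathcal M_H}\sum_vb(\{v\})x_d(v)
 =\max_{b\in\mathcal M_H}\min_{d\in\mathcal D}\sum_vb(\{v\})x_d(v)\le a.
\]
By LP duality, there are $d\in\mathcal D$ and $y$ with $y[v]\ge x_d(v)$ for all $v$ and $\nm y\le a$. Minimising $\nm y$ is a semidefinite program, in which we may require $y\le2$. The point with $y\equiv1$ and $d(e,e')=3/4$ for $e\ne e'$ is feasible together with a ball of inverse polynomial radius. The ellipsoid method~\cite{GLS} therefore finds a feasible pair $(d,y)$ with $\nm y\le a+1$.

Choose a rational $\Delta=\Theta\bigl(1/\sqrt{\log(2+\nm y)}\bigr)$ with a small enough constant that $\Delta\le1/40$ and $9\Delta\le c/\sqrt{\log(40(2+\nm y)/\Delta)}$. Then $\nm y/\Delta=O(\kappa)$. Put $x(v)=y[v]$ if $y[v]\le\Delta$, and $x(v)=\infty$ otherwise. We have $D_x\ge d$, and $y/\Delta$ covers every function $E\to[0,1]$ that is $(1/\Delta)$-Lipschitz for $D_x$. It thus suffices to find edge sets $P_0,P_1$, each of $\pi$-weight $\Omega(1)$, with $D_x(P_0,P_1)\ge\Delta$. We then take $g=\clip(D_x(\cdot,P_0)/\Delta)$.

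\smallskip\emph{Small classes.}
Partition $E$ into classes of mutually finite $D_x$-distance, and call a class small if its diameter is at most $2\Delta$. By \eqref{eq:spread}, a small class has weight at most $2/3$. If the small classes have total weight at least $1/10$, then some union of them has weight in $[1/10,2/3]$. Take this union and its complement.

\smallskip\emph{Large classes.}
Otherwise, let $e$ lie in a class that is not small. Some geodesic from $e$ has an initial segment of length in $(\Delta,2\Delta]$. An edge contains at most two vertices of this segment, and an edge containing one is within distance $2\Delta$ of $e$. So the ball of radius $2\Delta$ around $e$ has $y$-weight at least $\Delta/2$. A maximal set of such edges with pairwise distances greater than $4\Delta$ therefore has $n_0\le2\nm y/\Delta$ members. Call them centres.

Discard the small classes, and move the $\pi$-weight of each remaining edge to a centre within distance $4\Delta$. Replace a centre of weight $u$ by $\lfloor20n_0u\rfloor$ copies of its vector. This gives between $17n_0$ and $20n_0$ vectors. By \eqref{eq:spread}, their average $d$-distance is at least $\frac12-\frac1{10}-4\Delta-\frac1{20}\ge\frac14$. Proposition~\ref{prop:arv} gives two sets of centres, each of weight at least $17c/20$, at distance at least $9\Delta$. We find such sets by trying all $3^{n_0}=2^{O(\kappa)}$ possibilities. The edges moved to them form $P_0$ and $P_1$.
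\end{proof}

\subsection{Soft Partitions with Short Descriptions}

Our algorithm must balance a weighting $\xi$ that depends on the current assignment, while using few different separators overall. Multiplicative weights achieve this when an upper bound $\xi^+$ is known in advance.

\begin{lemma}\label{lem:partition}
For every $\eta\in(0,1)$ there is an integer $p$ such that the following holds for every power of two $q$. Given weightings $\xi\le\xi^+$ and $\omega$ with $\nm\xi\le5$, one can compute $\psi_1,\dots,\psi_p:E\to[0,1]$ and a common cover $\zeta$ of them, with $\nm\zeta=O(pq\kappa)$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\max_\beta\psi_\beta(e)=1$ for every edge $e$;
\item each $\supp\psi_\beta$ has at most one edge or has $\xi$-weight at most $\eta$;
\item the set $S$ of edges lying in at least two supports has $\omega(S)\le p\nm\omega/q$;
\item the output is determined by $\xi^+$, $\omega$ and $O_\eta(\log(2+\nm{\xi^+}))$ further bits.
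\end{enumerate}
The computation uses Lemma~\ref{lem:soft} at most $O_\eta(\log(2+\nm{\xi^+}))$ times.
\end{lemma}
\begin{proof}
We build a binary tree of edge sets with root $E$. A set $P$ is a leaf if $|P|\le1$ or $\xi(P)\le\eta$. Otherwise put $\pi^*=\overline{\xi|_P}$ and start with $\pi=\overline{\xi^+}$. Apply Lemma~\ref{lem:soft} to $\pi$. If a side $T$ of the resulting $g$ has $|T|\ge2$ and $\pi^*(T)>1-\delta/4$, halve $\pi$ outside $T$, renormalise, and repeat.

The relative entropy $\sum_e\pi^*(e)\log(\pi^*(e)/\pi(e))$ is nonnegative and initially at most $\log(\nm{\xi^+}/\eta)$. Since $\pi(T)\le1-\delta$, an update changes it by at most $\delta/4+\log(1-\delta/2)\le-\delta/4$. The loop thus ends after $O_\eta(\log(2+\nm{\xi^+}))$ rounds, each described by $O(1)$ bits.

For the final $g$, choose $i\in\{0,\dots,q-1\}$ with $\omega(\{i<qg<i+1\})\le\nm\omega/q$, and put $\tilde g=\clip(qg-i)$. Label the two tree edges below $P$ by $\clip(2\tilde g)$ and $\clip(2-2\tilde g)$. The children are the intersections of $P$ with the supports of the labels. Each lies in a side of $g$, so it has at most one edge or $\xi$-weight at most $(1-\delta/4)\xi(P)$. The depth is therefore bounded in terms of $\eta$, and there are at most $p=p(\eta)$ leaves.

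For each leaf $\beta$, let $\psi_\beta$ be the minimum of the labels above it. Pad the list with zero functions. The support of $\psi_\beta$ is the leaf set, which gives (ii). At every $e\in E$ one of any two sibling labels equals $1$, which gives (i). An edge of $S$ satisfies $0<\tilde g<1$ at some inner node, which gives (iii). For (iv), record the shape of the tree and the rounds of each loop. Finally, let $\zeta$ be $2q$ times the sum of the covers of the final functions $g$.
\end{proof}

\subsection{Rounding Soft Separators and Decompositions}

This subsection is not needed for the algorithm. We use the following form of a lemma of Marx~\cite{Marx11}, stated in~\cite[Lemma~3.6]{Lan}. Let $b$ be nonnegative, monotone and subadditive. Suppose that for every $X\subseteq V$ there is $S$ with $b(S)\le r$ such that $b(C\cap X)\le(1-\delta)b(X)$ for all components $C$ of $H-S$. Then the $b$-width of $H$ is at most $2r/\delta+r$. The two threshold roundings below follow Korchemna et al.~\cite{KLSSX}.

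\begin{proof}[Proof of Theorem~\ref{thm:width}]
Let $b\in\{\rho,\rho^*\}$, let $X\ne\emptyset$, and let $\gamma$ be a cover attaining $b(X)$. Lemma~\ref{lem:soft}, applied to $\overline\gamma$, gives $g$ and $y$. For $t\in(0,1)$, let $S_t$ be the set of vertices crossing $\{g>t\}$. Delete $S_t$, and also the vertices of any side that consists of a single edge. The edges meeting a remaining component $C$ all lie in one side, and this side has at least two edges. Hence $b(C\cap X)\le(1-\delta)b(X)$. It remains to bound the expectation of $b(S_t)$ for uniformly random $t$.

\smallskip\emph{Incidence degeneracy.}
Orient the incidence graph with out-degrees at most $\mu=\mu(H)$. Suppose that the edges to which $v$ points supply at least half of $y[v]$. One of them then has $y(e)\ge\osc_g(v)/(2\mu)$, and $v\in S_t$ implies $|g(e)-t|\le2\mu y(e)$. The expected number of edges satisfying this last inequality is at most $4\mu\nm y$. Each remaining vertex receives at least half of $y[v]$ from edges pointing to it. The oscillations of these vertices thus sum to at most $2\mu\nm y$, which bounds their expected number in $S_t$. So $\mathbb E\,\rho(S_t)\le6\mu\nm y$.

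\smallskip\emph{Primal independence.}
Write $\alpha=\alpha(H)$. Let $x(v)=\osc_g(v)$ if this is at least $1/(4\alpha)$, and $x(v)=0$ otherwise. A geodesic has at most $2\alpha$ vertices, so $D_x(\{g=0\},\{g=1\})\ge1/2$. Replace $g$ by $g'=\clip(2D_x(\cdot,\{g=0\}))$, whose sides are contained in those of $g$. The vertices crossing $\{g'>t\}$ with $2^{-j-1}<x(v)\le2^{-j}$ are fractionally covered by $2^{j+1}y$ restricted to $\{|g'-t|\le2^{1-j}\}$. This weighting has expected total at most $8\nm y$. Only $0\le j\le\log(4\alpha)$ can occur, which proves the second bound.

\smallskip\emph{The lower bound.}
For $n\ge2$, let $H_n$ have the edges of the $n$-dimensional cube as its vertices and the $2^n$ stars as its edges. It has degree two. A member of $\mathcal M_{H_n}$ is a fractional matching of the cube. In a subcube of dimension $i$ it has total weight at most $2^{i-1}$, so some direction has weight at most $2^{i-1}/i$. Split recursively along such directions. Give each subcube the bag of all cube edges cut at it or at its ancestors. This is a tree decomposition, and so
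\[
 \adw(H_n)\le\sum_{i=1}^n2^{i-1}/i=O(2^n/n).
\]
Conversely, every tree decomposition has a bag $S$ that is balanced for the uniform distribution. Degree two gives $\rho(S)\le2\rho^*(S)$. Deleting the centres of $\rho(S)$ stars covering $S$ leaves components of at most $2^{n-1}$ cube vertices. Unless $\rho(S)\ge2^{n-2}$, some union of these components has between $2^{n-2}$ and $2^{n-1}$ vertices. By Harper's theorem~\cite{Harper}, such a set has $\Omega(2^n/\sqrt n)$ outside neighbours. Thus $\fhw(H_n)=\Omega(2^n/\sqrt n)=\Omega(a\sqrt{\log2a})$ for $a=\adw(H_n)$. The first bound of the theorem shows that $a\to\infty$.
\end{proof}

\section{Cuts that Adapt to the Assignment}\label{sec:cuts}

Rounding at a fixed threshold can lose a logarithmic factor in the exponent, because it pays separately for each scale of oscillation. We instead assign vertices scale by scale, and let their values guide a search for the threshold. The search is a derandomised walk on dyadic intervals.

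\subsection{A Walk on Dyadic Intervals}

Fix $J\ge1$. No constant in this subsection depends on $J$. A \emph{node} of level $j\in\{0,\dots,J\}$ is a closed dyadic interval $z\subseteq[0,1]$ of length $|z|=2^{-j}$, identified with a binary word of length $j$. The nodes form a binary tree. Two nodes are \emph{neighbours} if they are consecutive on the same level.

The \emph{mark} of a node $Q$ is its point at relative position $1/6=0.0010101\ldots$ in binary. Let $\act(z)$ be the set of nodes $Q\supseteq z$ whose mark lies in $z$. Equivalently, $z=Qw$ for a prefix $w$ of $0010101\ldots$. Thus $z\in\act(z)$. If $w$ has at least two letters, it begins at the last occurrence of $00$ in $z$. Hence $|\act(z)|\le3$.

Put $\varepsilon=1/120$. We define a flow as the sum of three parts.
\begin{itemize}
\item One unit enters at the root and splits evenly down the tree. An amount $2^{-J}$ exits at each leaf.
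\item Each node $z$ sends $\varepsilon|z|$ to each of its neighbours.
\item For each $z$ and each $Q\in\act(z)\setminus\{z\}$, an amount $\varepsilon|z|$ goes from $z$ directly to $Q$ and returns down the tree.
\end{itemize}
The third part adds at most $4\varepsilon|z|$ to the tree arc entering $z$. Indeed, a cycle using this arc has its top in $\act(z)\setminus\{z\}$, and for each top the bottoms form a chain inside $z$. The total flow $T(z)$ through $z$ therefore lies between $|z|$ and $(1+8\varepsilon)|z|$.

The \emph{forward walk} follows an outgoing arc, or exits, with probability proportional to flow. Each node has at most six outgoing arcs. For $x\in[0,1]$, fix a leaf containing $x$. Let $K_z(x)$ be $2^J$ times the probability that the forward walk from $z$ exits at that leaf. If $z$ is not a leaf and $z'$ is the next node, then $K_z=\mathbb E\,K_{z'}$. Finally, let $r(z)$ count the pairs of equal consecutive letters in the word $0z$.

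\begin{lemma}\label{lem:walk}
There is a rational constant $c_0>0$ such that:
\begin{enumerate}[label=(\roman*)]
\item $K_{[0,1]}\equiv1$;
\item $K_z(x)\ge c_0/|Q|$ whenever $Q\in\act(z)$ and $\dist(x,Q)\le13|Q|$;
\item if $\act(z)$ contains a node of level $j$, then $r(z)\le j+2$;
\item if $z$ is not a leaf and $z'$ is the next node, then $\mathbb E\,2^{-r(z')}\le\frac78\,2^{-r(z)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let the \emph{backward walk} start at the leaf of $x$ and follow incoming flow proportionally. Reversing paths shows that $T(z)K_z(x)$ is its expected number of visits to $z$. The walk ends almost surely, and it ends with probability $1/T([0,1])$ at each visit to the root. This gives (i).

From a node $u$ other than the root, the backward walk moves to the parent with probability at least $1-8\varepsilon$. This doubles $|u|$ and does not increase $\dist(x,u)$. Every other move goes to a neighbour or a descendant, and increases $\dist(x,u)$ by at most $|u|$. Since $8\varepsilon\le(1-16\varepsilon)/2$, the quantity $\dist(x,u)-|u|/2$ is a supermartingale until the root is reached. The walk rises one level at a time, so we may stop it on first reaching the level of $Q$. By Markov's inequality, $\dist(x,u)\le|Q|$ then holds with probability at least $1/2$. In that case at most $16$ moves to neighbours, each of probability at least $\varepsilon/2$, lead to $Q$. Hence $K_Q(x)=\Omega(1/|Q|)$. If $Q\ne z$, the arc from $z$ to $Q$ gives $K_z\ge(\varepsilon/2)K_Q$. This proves (ii).

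For $Q\in\act(z)$, the form $z=Qw$ gives $r(z)\le r(Q)+2$, and (iii) follows. The two children of $z$ have $r$-values $r(z)$ and $r(z)+1$. Neighbours have the forms $w01^i$ and $w10^i$, so their $r$-values differ by one. Therefore
\[
 \mathbb E\,2^{r(z)-r(z')}\le\tfrac{1+4\varepsilon}2\bigl(1+\tfrac12\bigr)+2\varepsilon\cdot2+2\varepsilon\cdot4=\tfrac78.\qedhere
\]
\end{proof}

A \emph{trace} is a sequence $z_0,\dots,z_n$ that starts at the root, follows arcs, and ends at its first leaf. Step $s$ \emph{activates} the nodes in $\act(z_s)$. The \emph{threshold} $t$ of the trace is the midpoint of $z_n$. For $0\le j\le J$, let $d_j(x)$ be $2^j$ times the distance from $x$ to the union of the activated nodes of level $j$. The marks ensure that, however far the trace drifts sideways, it activates a nearby node on every coarser level.

\begin{lemma}\label{lem:trace}
Every trace satisfies $d_j\le1+2^{j-l}d_l$ for $j\le l\le J$. In particular, $d_j(t)\le1$.
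\end{lemma}
\begin{proof}
For a node $Q$ of level $j$, let $O_Q$ be the open interval of radius $|Q|$ around its mark, so that $Q\subseteq O_Q$. We show by induction on $s$ that if $z_s$ has level at least $j$, then $z_s\subseteq O_Q$ for some activated $Q$ of level $j$. If $z_s$ has level $j$, take $Q=z_s$. Otherwise $z_{s-1}$ has level at least $j$ and lies in some such $O_Q$. Since $z_s$ meets $z_{s-1}$, it either lies in $O_Q$ or contains an endpoint of $O_Q$. That endpoint is the mark of a neighbour $Q'$ of $Q$ and is interior to $Q'$. In this case $Q'\in\act(z_s)$ and $z_s\subseteq Q'\subseteq O_{Q'}$.

An activated node of level $l\ge j$ contains some $z_s$. It therefore lies in an activated node of level $j$ or in a neighbour of one. This gives the inequality. For the last claim, use $d_J(t)=0$.
\end{proof}

\subsection{The Outcomes of a Cut}

A \emph{cut} $(f,y,\nu,W)$ consists of a function $f:E\to[0,1]$, a weighting $y$ that covers $f$ at every vertex of $W\subseteq V$, and a weighting $\nu$ with $\nm\nu\le1$ and $\nu\ge1/(3m)$ on $\supp f$. The search will avoid places where $\nu$ is concentrated.

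A node $Q$ \emph{exposes} $v\in W$ if $|Q|/2<\osc_f(v)\le|Q|$ and all of $I_f(v)$ is within distance $3|Q|$ of $Q$. Given a trace, let $X_s$ be the set of vertices exposed by nodes activated in steps $0,\dots,s$, and put $X_{-1}=\emptyset$. Define
\[
 w_s(e)=(2/c_0)\,K_{z_s}(f(e))\,y(e).
\]
If $Q\in\act(z_s)$ exposes $v$, then Lemma~\ref{lem:walk}(ii) gives $w_s[v]\ge2y[v]/|Q|\ge1$. So the triples $(X_{s-1},X_s,w_s)$ are layers, which we call the layers of the trace. Layer $s$ depends only on the cut and on $z_0,\dots,z_s$.

\begin{lemma}\label{lem:expose}
Fix a cut, a trace, a vertex $v\in W$ and a level $j$.
\begin{enumerate}[label=(\roman*)]
\item If $\osc_f(v)>8\cdot2^{-j}$ and $d_j\le5$ somewhere on $I_f(v)$, then an activated node of level less than $j$ exposes $v$.
\item If an activated node of level at least $j$ exposes $v$, then $d_j\le4$ throughout $I_f(v)$.
\end{enumerate}
\end{lemma}
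\begin{proof}
For (i), choose $l$ with $2^{-l-1}<\osc_f(v)\le2^{-l}$. Then $l<j-3$, so Lemma~\ref{lem:trace} gives a point of $I_f(v)$ with $d_l\le2$. The whole interval is within $3\cdot2^{-l}$ of the activated node of level $l$ nearest to that point. For (ii), we have $d_l\le3$ on $I_f(v)$ for some $l\ge j$, and Lemma~\ref{lem:trace} applies again.
\end{proof}

\begin{lemma}\label{lem:cut}
There are a constant $C_1\ge1$ and a choice of $J=O(\log m)$ with the following property. For every cut one can list, in time $N^{O(1+\nm y)}$, a set of \emph{outcomes}. Each outcome is a trace $z_0,\dots,z_n$ together with a consistent assignment $\tau$ to $X_n$, and:
\begin{enumerate}[label=(\roman*)]
\item every consistent assignment defined on $\{v\in W:\osc_f(v)>0\}$ extends the assignment of exactly one outcome.
\end{enumerate}
Moreover, every outcome satisfies the following for all $l\le J$.
\begin{enumerate}[label=(\roman*),start=2]
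\item Each layer has $\nm{w_s}\le C_1\nm y$, and the charges of all layers under $\tau$ have total $O(\nm y\Lambda)$.
\item Nodes of level at most $l$ are activated only in steps $s\le C_1(l+1)$.
\item $\sum_{j\le l}2^j\,\nu(\{e:d_j(f(e))\le13\})\le C_1(l+1)$. If $\nu(e)\ge1/(3m)$, then $d_J(f(e))>13$.
\item Every vertex of $W$ that crosses $\{f>t\}$ lies in $\dom\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the potential
\[
 \Phi(s,z,\tau)=\sum_{e\in E}K_z(f(e))\Bigl(\nu(e)+\overline y(e)+\overline y(e)\frac{\lambda_e(\tau)}\Lambda\Bigr)+\Bigl(\frac87\Bigr)^s2^{-r(z)}.
\]
Start at the root with the empty assignment. In step $s$, branch over all consistent extensions $\tau$ of the current assignment to $X_s$. If $z_s$ is a leaf, output the trace and $\tau$. Otherwise follow the arc to a node $z_{s+1}$ minimising $\Phi(s+1,z_{s+1},\tau)$, breaking ties by a fixed rule.

Initially $\Phi\le4$ by Lemma~\ref{lem:walk}(i). Extending $\tau$ does not increase $\Phi$. Neither does the move, since a random forward step does not increase $\Phi$ in expectation. Thus $\Phi\le4$ throughout.

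If step $s$ activates a node of level at most $l$, then $(8/7)^s\le4\cdot2^{l+2}$ by Lemma~\ref{lem:walk}(iii). This proves (iii) and bounds the length of every branch by $O(J)$. An assignment as in (i) follows exactly one branch, which proves (i).

By Lemma~\ref{lem:walk}(ii), every activated $Q$ satisfies $\nu(\{e:\dist(f(e),Q)\le13|Q|\})\le4|Q|/c_0$. By (iii), only $O(l+1)$ nodes of level at most $l$ are activated. This proves the inequality in (iv). The second part of (iv) follows by taking the least $J$ with $C_1(J+1)2^{-J}<1/(3m)$.

Next, $\Phi\le4$ gives $\nm{w_s}\le8\nm y/c_0$. The total charge of layer $s$ equals $\nm{w_s}$ plus $2\nm y\Lambda/c_0$ times the drop in $\Phi$ caused by extending $\tau$ in step $s$. Summing over $s$ proves (ii), also for unfinished branches. Apply Lemma~\ref{lem:kraft}, with one layer and $P=E$, at each branching. The sum of $2^{-\text{total charge}}$ over the branches of any given length is then at most $1$. So there are $2^{O(\nm y\Lambda)}$ such branches, and the time bound follows.

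Finally, let $v\in W$ cross $\{f>t\}$. It lies in an edge $e\in\supp f$, and $d_J(f(e))>13$ by (iv). Since $t\in I_f(v)$ and $d_J(t)=0$, Lemma~\ref{lem:expose}(i) shows that $v$ is exposed. This proves (v).
\end{proof}

\section{Counting Homomorphisms in Polynomial Time}\label{sec:algo}

\subsection{Proof Overview}

We recursively split the edge set using cuts, and cache the answers to subproblems. The recursion has depth $O(\log m)$ and each cut has $N^{O(\kappa)}$ outcomes. A subproblem that depends on all earlier outcomes would therefore give only a quasipolynomial bound. We arrange that it depends on the full outcomes of only a constant number of cuts, which we call live.

To this end, we split a subproblem according to the distance from the live thresholds, as in a Whitney decomposition. The part at distance about $2^{-j}$ is affected only by the first $O(j)$ steps of each live trace. These steps have an $O(j)$-bit description, and the part is smaller by a factor $2^{\Omega(j)}$. Thus only $O(\log m)$ bits of old traces accumulate along a branch. The layers of these steps are called settled. We control the values on their vertices by balancing their charges with Lemma~\ref{lem:partition} and then applying Lemma~\ref{lem:kraft}.

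Fix $\eta=1/(432C_1)$, the corresponding $p$ from Lemma~\ref{lem:partition}, and a power of two $q\ge4000C_1p^4$. These are absolute constants.

\subsection{Recursive Calls}

A \emph{call} carries the following data.
\begin{itemize}
\item Edge sets $F\subseteq U\subseteq U^-$ and a consistent assignment $\sigma$.
\item At most $3p^3$ \emph{live cuts} $(f_i,y_i,\nu_i,W_i)$. Each comes with a splitting $y_i=y_i'+y_i''$ into weightings, and
\begin{equation}\label{eq:nu}
 \nu_i=\tfrac13\bigl(\overline{y_i'}+\overline{y_i''}+\overline{\one_{U^-}}\bigr),\qquad
 W_i=\{v:y_i\text{ covers }f_i\text{ at }v\}.
\end{equation}
\item For each live cut, an outcome with threshold $t_i$ whose assignment $\tau_i$ is extended by $\sigma$, and an interval $\Sigma_i$ of one of the three types $(t_i,1]$, $[0,t_i]$ and $[0,1]$.
\item A list of \emph{settled layers}, formed by concatenating initial segments of the layer sequences of traces. We write $X\subseteq\dom\sigma$ for the union of their vertex sets, $\gamma$ for the sum of their weightings, and $c$ for the sum of their charges under $\sigma$. Thus $c\le\Lambda\gamma$.
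\item A function $g:E\to[0,1]$ with $g\ge1/2$ on $U$, and a weighting $b$ covering $g$. We write $G=\supp g$.
\end{itemize}
We maintain three invariants.
\begin{enumerate}[label=(I\arabic*)]
\item $F=\{e:f_i(e)\in\Sigma_i\text{ for all live }i\}$.
\item $V\setminus X\subseteq W_i$ for all live $i$.
\item $V(F)\cap\dom\sigma\subseteq X\cup\bigcup_i\dom\tau_i$.
\end{enumerate}
The \emph{visible mass} of the call is
\[
 M=\sum_i\nm{y_i''}+\sum_{i:\,y_i'(U)>0}\nm{y_i'}.
\]

The call returns the number $Z(F,\sigma)$ of consistent extensions of $\sigma$ to $\dom\sigma\cup V(F)$. By (I1), (I2) and Lemma~\ref{lem:cut}(v), every vertex crossing $F$ lies in $\dom\sigma$. An extension is therefore consistent exactly when it satisfies the relations $R_e$ with $e\in F$. In particular, $Z(F,\sigma)$ depends only on $F$ and $\sigma|_{V(F)}$.

The initial call has $F=U=U^-=E$, the empty assignment, no cuts or layers, $g\equiv1$ and $b=0$. It returns the number of homomorphisms. Calls with $|F|\le1$ are answered directly, and all other calls are \emph{proper}.

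\subsection{Distance from the Live Thresholds}

Fix a proper call, and let $d_{i,j}$ be the function $d_j$ of the $i$th live trace. For $0\le j\le J$, define
\begin{gather*}
 h_{i,j}(x)=\one_{\Sigma_i}(x)\clip(d_{i,j}(x)-4),\qquad h_j(e)=\min_ih_{i,j}(f_i(e)),\\
 u_j(e)=2^j\,\one_U(e)\sum_{i:\,d_{i,j}(f_i(e))\le13}y_i(e).
\end{gather*}
An empty minimum is $1$. For $j>J$, put $h_j=h_J$ and $u_j=u_J$. Let $X^{<j}$ consist of $X$ and all vertices exposed, in some live cut, by an activated node of level less than $j$. Note that $X^{<j}\subseteq\dom\sigma$.

\begin{lemma}\label{lem:cutoff}
The following hold for all $j,l\ge0$.
\begin{enumerate}[label=(\roman*)]
\item $\supp h_j\subseteq F$, and $h_{j+1}=1$ on $\supp h_j$. Moreover, $h_J=\one_F$ and $u_J=0$.
\item $V(\supp h_j)\cap\dom\sigma\subseteq X^{<j}$.
\item $u_j$ covers $h_j$ at every vertex outside $X^{<j}$.
\item $\sum_{j\le l}\nm{u_j}\le3C_1(l+1)M$.
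\item At most $O((j+1)2^{-j})\,|U^-|$ edges of $F$ have $h_j<1$.
\item If $l\ge j+3$, $h_j(e)>0$, $e'\in F$ and $h_l(e')<1$, then $e\cap e'\subseteq\dom\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The inclusion follows from (I1). By Lemma~\ref{lem:trace}, $d_{i,j}>4$ implies $d_{i,j+1}>6$. Since $\nu_i\ge1/(3m)$ on $U$, Lemma~\ref{lem:cut}(iv) gives $d_{i,J}(f_i(e))>13$ for $e\in U$. This proves the claims about level $J$. It now suffices to prove the other statements for levels up to $J$.

(ii) If an activated node of level at least $j$ exposes $v$, then $h_j$ vanishes on all edges at $v$ by Lemma~\ref{lem:expose}(ii). Now use (I3).

(iii) Let $v\notin X^{<j}$ have $\osc_{h_j}(v)>0$. By (ii), $v\notin\dom\sigma$. So $v$ does not cross $F$, and all edges at $v$ lie in $F\subseteq U$. Fix a live cut $i$. The function $h_{i,j}$ is $2^j$-Lipschitz because $d_{i,j}(t_i)\le1$. If $d_{i,j}>5$ throughout $I_{f_i}(v)$, then $h_{i,j}$ is constant on this interval. Otherwise (I2) and Lemma~\ref{lem:expose}(i) give $\osc_{f_i}(v)\le8\cdot2^{-j}$, so $d_{i,j}\le13$ throughout the interval. Cut $i$ then contributes $2^jy_i[v]\ge2^j\osc_{f_i}(v)$ to $u_j[v]$. Summing over $i$ proves the claim.

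(iv) Apply Lemma~\ref{lem:cut}(iv), using $y_i'\le3\nm{y_i'}\nu_i$ and $y_i''\le3\nm{y_i''}\nu_i$. A weighting $y_i'$ with $y_i'(U)=0$ contributes nothing to $u_j$.

(v) Each such edge has $d_{i,j}(f_i(e))<5$ for some $i$, and $\nu_i(e)\ge1/(3|U^-|)$. Apply Lemma~\ref{lem:cut}(iv).

(vi) For some $i$ we have $d_{i,l}(f_i(e'))<5$, and so $d_{i,j}(f_i(e'))<2$ by Lemma~\ref{lem:trace}. On the other hand, $d_{i,j}(f_i(e))>4$. Every $v\in e\cap e'$ thus has $\osc_{f_i}(v)>2\cdot2^{-j}>8\cdot2^{-l}$. By (I2) and Lemma~\ref{lem:expose}(i), $v\in X^{<l}$.
\end{proof}

\subsection{The Recursive Step}

\emph{Stages.}
Let $k_{\max}$ be the least positive integer with $4^{k_{\max}}\ge J$. For each \emph{stage} $k\in\{1,\dots,k_{\max}\}$, let $j_k$ be the least $j\in(4^k,2\cdot4^k]$ minimising $\nm{u_j}+\nm{u_{j-1}}$. By Lemma~\ref{lem:cutoff}(iv), the minimum is at most $18C_1M$. Put $\chi_1=h_{j_1}$ and $\omega_1=u_{j_1}$, and for $k\ge2$ put
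\[
 \chi_k=\min\{h_{j_k},\,1-h_{j_{k-1}-1}\},\qquad \omega_k=u_{j_k}+u_{j_{k-1}-1}.
\]
Set $\omega_k=0$ when $k$ is not a stage. Then $\omega_k$ covers $\chi_k$ outside $X^{<j_k}$, and
\begin{equation}\label{eq:omega}
 \nm{\omega_k}\le36C_1M.
\end{equation}
Each $\chi_k$ is supported in $F$. By Lemma~\ref{lem:cutoff}(i), every $e\in F$ has $\chi_k(e)=1$ for the least $k$ with $h_{j_k}(e)=1$. If $k'\ge k+2$, then $j_{k'-1}-1\ge j_k+3$, so parts (i) and (vi) of that lemma give
\begin{equation}\label{eq:apart}
 \supp\chi_k\cap\supp\chi_{k'}=\emptyset,\qquad V(\supp\chi_k)\cap V(\supp\chi_{k'})\subseteq\dom\sigma.
\end{equation}

\smallskip\emph{Tiles.}
For $0\le k\le k_{\max}+1$, put $\xi_k^0=\overline{\omega_k}+\overline b+\overline{\one_U}+\overline{\gamma|_G}$. Apply Lemma~\ref{lem:partition} with
\begin{equation}\label{eq:xi}
 \xi=\xi_k^0+\frac{c|_G}{\max\{\Lambda,c(G)\}},\qquad
 \xi^+=\xi_k^0+\gamma|_G,\qquad
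 \omega=\omega_{k-1}+\omega_k+\omega_{k+1}.
\end{equation}
Denote the functions by $\psi_{k,1},\dots,\psi_{k,p}$, their cover by $\zeta_k$, and their overlap set by $S_k$.

A \emph{tile} is a tuple $\theta=(k,\beta_{k-1},\beta_k,\beta_{k+1})$, where $k$ is a stage and $1\le\beta_l\le p$. With $l$ ranging over $k-1,k,k+1$, define
\begin{align*}
 P_\theta&=\bigcap_l\supp\psi_{l,\beta_l},&
 f_\theta&=\min\Bigl\{\chi_k,\ \min_l\clip(2\psi_{l,\beta_l}-1)\Bigr\},\\
 y_\theta&=\omega_k|_{P_\theta}+2\sum_l\zeta_l,&
 y_\theta'&=\omega_k|_{P_\theta\setminus\bigcup_lS_l},\qquad y_\theta''=y_\theta-y_\theta'.
\end{align*}
By Lemma~\ref{lem:min}, $y_\theta$ covers $f_\theta$ outside $X^{<j_k}$. Complete these data to a cut by \eqref{eq:nu}, with $U$ in place of $U^-$, and list its outcomes. They assign only vertices of $V(\supp\chi_k)$. Two tiles are \emph{adjacent} if their stages differ by at most one. In particular, each tile is adjacent to itself.

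\smallskip\emph{Children.}
Order the tiles lexicographically, and choose an outcome $(\text{trace},\tau_\theta)$ with threshold $t_\theta$ for each. Put
\[
 E_\theta=\{f_\theta>t_\theta\},\qquad
 F_\theta=E_\theta\setminus\bigcup_{\theta'<\theta}E_{\theta'},\qquad
 \sigma_\theta=\sigma\cup\bigcup_{\theta'\text{ adjacent to }\theta}\tau_{\theta'}.
\]
Every $e\in F$ has $f_\theta(e)=1$ for some $\theta$, so the sets $F_\theta$ partition $F$. By \eqref{eq:apart}, $F_\theta$ depends only on the outcomes of the tiles adjacent to $\theta$. Whenever these outcomes make $\sigma_\theta$ a well-defined consistent assignment, they define a child call as follows. Let $k$ be the stage of $\theta$, and put $j^*=2\cdot4^{k+3}$ and $\psi=\psi_{k,\beta_k}$.
\begin{itemize}
\item Replace $(F,U,U^-,\sigma)$ by $(F_\theta,\supp f_\theta,U,\sigma_\theta)$.
\item For each old live cut, settle the layers of its steps $s\le C_1(j^*+1)$.
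\item The new live cuts are those of the tiles $\theta'$ adjacent to $\theta$. Their intervals are $[0,t_{\theta'}]$ for $\theta'<\theta$, $(t_\theta,1]$ for $\theta'=\theta$, and $[0,1]$ for $\theta'>\theta$.
\item Replace $g$ by $\min\{g,\psi\}$ and $b$ by $b|_{\supp\psi}+\zeta_k$.
\end{itemize}
The new $g$ is at least $1/2$ on $\supp f_\theta$, and the new $b$ covers it by Lemma~\ref{lem:min}. Invariant (I1) holds by construction. By Lemma~\ref{lem:cut}(iii), the new set $X$ contains $X^{<j^*}$. This gives (I2) and, with Lemma~\ref{lem:cutoff}(ii), also (I3).

\begin{lemma}\label{lem:recurrence}
We have $Z(F,\sigma)=\sum\prod_\theta Z(F_\theta,\sigma_\theta)$, where the sum is over all choices of outcomes for which every $\sigma_\theta$ is well defined and consistent.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:cut}(i), an extension counted by $Z(F,\sigma)$ agrees with exactly one choice of outcomes, and this choice occurs in the sum. Conversely, fix a choice in the sum. By \eqref{eq:apart}, the union $\sigma^*$ of all $\sigma_\theta$ is well defined, and $\sigma^*|_{V(F_\theta)}=\sigma_\theta|_{V(F_\theta)}$ for each $\theta$. A vertex shared by two parts crosses both of them, so it is assigned by $\sigma^*$. Hence the extensions of $\sigma^*$ satisfying the relations in $F$ are obtained by extending independently in each part.
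\end{proof}

\begin{lemma}\label{lem:bounds}
In every proper call, the quantities $M$, $\nm b$, $c(G)/\Lambda$, $\nm{y_i}$ and $\nm{y_\theta}$ are $O(\kappa)$.
\end{lemma}
\begin{proof}
Consider a proper child defined by $\theta=(k,\beta_{k-1},\beta_k,\beta_{k+1})$, and denote its data by hats. The set $\hat U$ has at least two edges and lies in $\supp\psi_{l,\beta_l}$ for $|l-k|\le1$. So these three supports satisfy the weight bound in Lemma~\ref{lem:partition}(ii).

Fix a stage $l$ with $|l-k|\le1$. The weightings $y_{\theta'}'$ of the tiles $\theta'$ of stage $l$ are restrictions of $\omega_l$ to disjoint sets. Suppose that $y_{\theta'}'(\hat U)>0$. Then $P_\theta$ and $P_{\theta'}$ share an edge outside $S_l$, so $\theta'$ also uses the index $\beta_l$ at position $l$. These weightings therefore have total at most $\omega_l(\supp\psi_{l,\beta_l})\le\eta\nm{\omega_l}$. By Lemma~\ref{lem:partition}(iii) and \eqref{eq:omega}, every tile has $\nm{y_{\theta'}''}\le(9p/q)\cdot36C_1M+O(\kappa)$. There are at most $3p^3$ adjacent tiles, so
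\[
 \hat M\le36C_1M\,(3\eta+27p^4/q)+O(\kappa)\le M/2+O(\kappa).
\]
Initially $M=0$. Thus $M=O(\kappa)$ in every proper call, and \eqref{eq:omega} gives $\nm{y_\theta}=O(\kappa)$. Every live cut comes from a tile of the parent, so also $\nm{y_i}=O(\kappa)$.

Finally, $\hat G=G\cap\supp\psi_{k,\beta_k}$. By \eqref{eq:xi} and Lemma~\ref{lem:cut}(ii),
\[
 \nm{\hat b}\le\eta\nm b+O(\kappa),\qquad
 \hat c(\hat G)\le\eta\max\{\Lambda,c(G)\}+O(\kappa\Lambda).
\]
The remaining bounds follow by induction.
\end{proof}

For a proper child at stage $k$, the same two facts give
\begin{equation}\label{eq:shrink}
 |\hat U|\le\eta|U|,\qquad \hat\gamma(\hat G)\le\eta\gamma(G)+O(\kappa4^k).
\end{equation}
In particular, the recursion has depth $O(\log m)$.

\subsection{The Number of Subproblems}

The \emph{frame} of a call consists of $U$, $U^-$, the live cuts with their splittings and interval types, the settled layers, $g$ and $b$. It omits $F$, $\sigma$, the charges and the live outcomes. In the next two lemmas the input is fixed, and we consider the full recursion tree without caching.

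\begin{lemma}\label{lem:frames}
The proper calls have $m^{O(\kappa)}$ distinct frames.
\end{lemma}
\begin{proof}
We first show that the frame of a child at stage $k$ is determined by the frame of its parent and $O(4^k+\gamma(G))$ bits. Record the tile $\theta$. For each live cut of the parent, record the steps $s\le C_1(j^*+1)$ of its trace and the node of level $\min\{j^*,J\}$ containing its threshold. Since out-degrees are at most six, this takes $O(4^k)$ bits.

These data determine the newly settled layers. By Lemma~\ref{lem:cut}(iii), they determine $d_{i,j}$ for $j\le\min\{j^*,J\}$. They also determine $h_{i,j}$, because a point with $d_{i,j}>4$ is more than $3\cdot2^{-j}$ away from $t_i$. We therefore know $h_j$ and $u_j$ for $j\le j^*$, and hence $j_l$, $\chi_l$ and $\omega_l$ for $l\le k+3$. For $|l-k|\le2$, this determines the weightings $\xi^+$ and $\omega$ in \eqref{eq:xi}. By Lemma~\ref{lem:partition}(iv), another $O(\log(2+\gamma(G)))$ bits determine the corresponding partitions. These give the cuts of all tiles adjacent to $\theta$, and with them the frame of the child.

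Now consider a chain of proper calls starting at the initial call. Index its data by the depth $r$, and let $k_r$ be the stage used to pass from depth $r$ to depth $r+1$. Put $U_{-1}=E$, so that $U_r^-=U_{r-1}$. If $k_r\ge2$, then $h_j<1$ on $U_{r+1}\subseteq F_r$ for $j=j_{k_r-1}-1\ge4^{k_r-1}$. Lemma~\ref{lem:cutoff}(v) gives
\[
 4^{k_r}=O\bigl(1+\log(|U_{r-1}|/|U_{r+1}|)\bigr),
\]
and this also holds when $k_r=1$. The logarithms telescope, so $\sum_r4^{k_r}=O(\log m)$. By \eqref{eq:shrink}, $\sum_r\gamma_r(G_r)=O(\kappa\log m)$. Concatenating the records in self-delimiting form describes the last frame of the chain in $O(\kappa\log m)$ bits.
\end{proof}

\begin{lemma}\label{lem:keys}
The proper calls with a given frame have $N^{O(\kappa)}$ distinct pairs $(F,\sigma|_{V(F)})$.
\end{lemma}
\begin{proof}
There are $N^{O(\kappa)}$ choices for the live outcomes. They determine $F$ by (I1). By (I3), it remains to bound the number of possible restrictions of $\sigma$ to $X\cap V(U)$. The set $X$ and the settled layers are fixed by the frame.

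Consider the auxiliary cut $(\clip(2g),\,2b,\,\overline{\one_E},\,X)$. It has $N^{O(\kappa)}$ outcomes, and $\sigma|_X$ extends one of them. Fix this outcome, with assignment $\tau$ and threshold $t$, and put $P=\{\clip(2g)>t\}$. Then $U\subseteq P\subseteq G$. By Lemma~\ref{lem:cut}(v), every vertex of $X$ crossing $P$ lies in $\dom\tau$. By Lemma~\ref{lem:bounds}, $c(P)\le c(G)=O(\kappa\Lambda)$. Lemma~\ref{lem:kraft}, applied to the settled layers, now leaves at most $2^{O(\kappa\Lambda)}=N^{O(\kappa)}$ possible restrictions of $\sigma$ to $X\cap V(P)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run the recursion and cache each answer under the key consisting of the depth, $F$ and $\sigma|_{V(F)}$. This is correct because the answer depends only on the key. Each key is expanded at most once. By Lemmas~\ref{lem:frames} and~\ref{lem:keys}, we therefore expand $N^{O(\kappa)}$ calls.

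Within a call, each stage has $p^3$ tiles, and so $N^{O(\kappa)}$ joint choices of outcomes. In Lemma~\ref{lem:recurrence}, the factor for a tile of stage $k$ and the condition on its assignment depend only on the choices for stages $k-1,k,k+1$. Dynamic programming along the stages thus evaluates the sum with $N^{O(\kappa)}$ arithmetic operations and child calls. Constructing the partitions and listing the outcomes also takes time $N^{O(\kappa)}$.

All numbers have polynomial bit length. The functions on $E$ and their covers arise from outputs of Lemma~\ref{lem:soft} by minima, maxima and integer affine operations, so their values remain multiples of $2^{-\lceil\log m\rceil}$. The values $K_z(x)$ are computed once, from a rational linear system of size $m^{O(1)}$. All other weightings are obtained directly from these, and the counts are at most $N^{|V|}$.
\end{proof}

\section{Complexity Consequences}\label{sec:consequences}

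For hardness we use~\cite[Theorem~1.4]{Lan}: if a recursively enumerable class $\cH$ has unbounded submodular width, then $\pHom(\cH)$ is $\wone$-hard. Marx~\cite{Marx13} had earlier excluded fixed-parameter tractability for these classes under the Exponential Time Hypothesis.

\begin{proof}[Proof of Theorem~\ref{thm:collapse}]
Since $\adw\le\subw$, Theorem~\ref{thm:main} gives (i)$\Rightarrow$(ii). Statement (ii) implies (iii) and (iv), and each of these implies (v). The hardness theorem gives (v)$\Rightarrow$(i).
\end{proof}

Only the last implication uses recursive enumerability or a complexity assumption.

\section{Further Details on Related Work}\label{sec:related}

\paragraph{Algorithms for bounded submodular width}
The closest earlier results are those of Lanzinger~\cite{Lan}, whose algorithms evaluate the instance on a single fractional hypertree decomposition. That method cannot give a constant exponent when $\fhw$ is unbounded. Letting the decomposition depend on the data goes back to Marx~\cite{Marx11,Marx13}. The same idea underlies PANDA~\cite{PANDA} and Guanaco~\cite{Guanaco}, whose exponents are essentially $\subw$ for a fixed pattern. Their time bounds are not polynomial in the size of the pattern. Theorem~\ref{thm:main} removes this dependence at the price of a large constant in the exponent.

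\paragraph{Width comparisons}
The minimax step in Lemma~\ref{lem:soft} is Lanzinger's, who applied it to the linear relaxation of~\cite{KLSSX}. Feige, Hajiaghayi and Lee~\cite{FHL} used the method of~\cite{ARV} for vertex separators and treewidth. Rounding a semidefinite solution that is covered by few balls also appears in~\cite{OT}. The cube is a standard example of the gap between vertex and edge expansion. In the hypergraphs $H_n$, any two intersecting edges share a vertex that lies in no other edge. They thus have private intersections in the sense of~\cite{LanCuts}, and also refute the bound $\ghw=O(\adw)$ for such hypergraphs, which was left open in~\cite{Lan}.

\paragraph{Sources of the techniques}
Ordering the vertices of a fractional separator by dyadic scale, and paying only for conditional information, comes from Marx's rounding for submodular functions~\cite[Section~5]{Marx13}. There the cost function is known before the threshold is chosen. In Lemma~\ref{lem:cut} the costs become known only as values are assigned, and the outcomes are disjoint. The marks are a version of the one-third trick for dyadic grids, and the walk is derandomised by conditional expectations. Lemma~\ref{lem:partition} uses the usual relative entropy analysis of multiplicative weights~\cite{AHK}. The stages are modelled on Whitney decompositions~\cite{Stein}, and backtracking with cached subproblems is standard in model counting~\cite{BDP}.

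\section{Conclusion}\label{sec:conclusion}

Bounded adaptive width suffices for counting homomorphisms in polynomial time. Assuming $\FPT\ne\wone$, recursively enumerable hypergraph classes therefore have a single tractability boundary, shared by decision and counting in both the classical and the parameterised setting.

\subsection{Open Problems}

\paragraph{The exponent.}
Can homomorphisms be counted in time $N^{O(\subw(H_A))}$? The hypergraphs $H_n$ show that the bound $O(\kappa)$ in Lemma~\ref{lem:soft} is optimal in terms of adaptive width, but this is not a lower bound for algorithms.

\paragraph{Classes of structures.}
Decision is fixed-parameter tractable for classes of structures whose cores have bounded submodular width~\cite{CGLP}. Theorem~\ref{thm:main} gives polynomial time if the core is supplied with the input. We do not know whether this is necessary.

\paragraph{Primal independence.}
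Our examples do not show that the factor $\sqrt{\log2a}$ is needed in the second bound of Theorem~\ref{thm:width}. Whether $\fhw=O(\log(2\alpha)\cdot\adw)$ remains open.

\end{document}
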